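\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\numberwithin{equation}{subsection}

\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\ad}{ad}
\newcommand{\n}{\mathfrak n}
\newcommand{\g}{\mathfrak g}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\ftop}{f_{\mathrm{top}}}
\newcommand{\pa}{\partial}

\begin{document}

\title[Fibers of noncommutative polynomials]{Fibers of noncommutative polynomials\\ and a sharp Schwartz--Zippel lemma for matrices}
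\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A noncommutative polynomial of degree $d$ defines a map from tuples of $n\times n$ matrices to $n\times n$ matrices. We determine the least possible codimension of a fiber of such a map for $n\ge 2d^2+d$, in any characteristic. It is the codimension of the variety $\{X^d=0\}$, which lies between $n^2/d$ and $n^2/d+d/4$. For smaller $n$ we determine it up to an error of $n$. The same results hold for loci of given rank.

We deduce a Schwartz--Zippel lemma for matrices with the optimal exponent, and the sharp upper bound for the dimension of the representation scheme of an algebra with a relation of degree $d$. The proof involves a degeneration to pairs of triangular tuples and a minimum principle for the ranks of derivatives of the polynomial.
\end{abstract}

\centerline{\sf Table of Contents}
\begin{center}\footnotesize
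\begin{tabular}{ll}
1.&{\tt Introduction}\\
2.&{\tt Rank loci and their degenerations}\\
3.&{\tt Triangular matrices}\\
4.&{\tt Additional results and examples}
\end{tabular}
\end{center}

\section{Introduction}

\subsection{}
Let $k$ be an algebraically closed field and let $F=k\langle x_1,\ldots,x_m\rangle$ be a free associative algebra. A polynomial $f\in F$ of degree $d\ge1$ gives a morphism
\[
f:\ \Mat_n^m\longrightarrow \Mat_n .
\]
The problem considered in this paper is to find how large a fiber of this morphism can be, in terms of $n$ and $d$ alone.

If $2n>d$, then $f$ is not an identity of $\Mat_n$, cf.\ \cite{AL}, so the zero fiber has positive codimension. Quantitative versions of this fact appear in several subjects. Bogdanov and Wee \cite{BW} analyzed the identity test that evaluates $f$ on random matrices. Larsen and Shalev bounded the fibers of word maps on finite simple groups \cite{LS1} and studied the analogous question for algebras \cite{LS2}.

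The closest earlier work is that of Glazer and Hendel. They ask how large the fibers of word maps are \cite[\S1.1.3]{GH}. For a nontrivial polynomial map as above, in characteristic zero, they obtain the lower bound $n^2/(25d^3)$ for the codimension of a fiber \cite[Theorem D]{GH}. We know of no better general bound in the literature.

To state the answer, put
\begin{equation}\label{tau}
\tau_d(n):=\min\big\{n_1^2+\cdots+n_d^2\ \big|\ n_i\in\mathbb Z_{\ge0},\ n_1+\cdots+n_d=n\big\}.
\end{equation}
The minimum is attained when the $n_i$ differ by at most one, so $n^2/d\le\tau_d(n)\le n^2/d+d/4$.

\begin{theorem}\label{intro}
Let $f\in F$ have degree $d\ge 1$. If $n\ge 2d^2+d$, then every fiber of $f:\Mat_n^m\to\Mat_n$ has codimension at least $\tau_d(n)$. For arbitrary $n$, every fiber has codimension at least $\tau_d(n)-n$. The zero fiber of $x_1^d$ has codimension exactly $\tau_d(n)$.
\end{theorem}

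Thus, on large matrices, no polynomial of degree $d$ has a bigger fiber than $x_1^d$. The theorem improves the above bound from \cite{GH} for all $n>d$. Some restriction on $n$ is needed in the first assertion, because of polynomial identities.

\subsection{}
Our argument runs as follows. One may assume that $f$ is homogeneous and that the fiber is the zero fiber. If $f$ does not vanish identically on commuting variables, it suffices to restrict to tuples of proportional matrices. The difficulty lies with the other polynomials. These may have exponentially many monomials, and it is not clear how to isolate one of them without losing powers of $d$.

We do not isolate a monomial. First, we degenerate the fiber so that its upper and lower triangular parts become independent. This bounds its codimension from below by {\em twice} the codimension of the set of strictly upper triangular solutions. Degenerations by weights are also the main tool of \cite{GH}. The family that we use is a linear case of the interpolation of Drinfeld and Gaitsgory \cite{DG} between a variety and its attracting and repelling loci.

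Next, we build a triangular solution one column at a time. Removing letters from the right end of $f$ gives polynomials $f=g_d,g_{d-1},\ldots,g_0$, with $g_0$ a nonzero constant. Each new column raises the rank of $g_0$, while the rank of $g_d$ must stay zero. A column that does not raise the rank of $g_r$ satisfies at least $\rk g_{r-1}-\rk g_r$ linear conditions. For $f=x^d$ this is the familiar description of triangular nilpotent matrices by Young tableaux, cf.\ \cite{Sp}. For general $f$ there is no tableau, since the ranks need not even be monotone in $r$. We replace it by a minimum principle, Lemma \ref{min}.

This already gives the bound $\tau_d(n)-n$. To remove the error, we choose the sequence $g_r$ generically, in two ways. The two choices have the same ranks. Unless $f$ is a product of linear forms, there is a value of $r$ for which the conditions that they impose are independent.

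\subsection{Random matrices}
The classical Schwartz--Zippel lemma \cite{Sc}, \cite{Zi} bounds by $d/|S|$ the probability that a nonzero commutative polynomial of degree $d$ vanishes at a random point with coordinates in a finite set $S$. Theorem \ref{intro} yields its matrix counterpart.

\begin{corollary}\label{SZ}
Let $K$ be any field, let $f\in K\langle x_1,\ldots,x_m\rangle$ have degree $d\ge1$, and let $B\in\Mat_n(K)$. Choose the entries of $X_1,\ldots,X_m\in\Mat_n(K)$ independently and uniformly from a finite nonempty set $S\subset K$. If $n\ge 2d^2+d$, then
\[
\Prob\big(f(X_1,\ldots,X_m)=B\big)\le (d/|S|)^{\tau_d(n)}.
\]
For arbitrary $n$, the same holds with the exponent $\tau_d(n)-n$.
\end{corollary}

The exponent $\tau_d(n)$ is optimal: for $S=K=\mathbb F_q$ one has $\Prob(X_1^d=0)\ge \frac14q^{-\tau_d(n)}$, see \S\ref{points}.

\subsection{Layout of the paper}
In \S2 we state the main result, Theorem \ref{main}, which concerns rank loci and contains Theorem \ref{intro}. We then treat products of linear forms and reduce the remaining case to triangular matrices. The triangular problem is solved in \S3, where the proof is completed. In \S4 we prove Corollary \ref{SZ}, give applications to representation schemes and Lie polynomials, and discuss examples.

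\begin{remark}
Our results concern dimensions only. The theorem of \cite{GH} quoted above also controls the jet schemes of the fibers, and we make no claim about those. Corollary \ref{SZ} gives no information when $|S|\le d$.
\end{remark}

\section{Rank loci and their degenerations}

\subsection{Basic definitions}
The codimension of a closed subvariety is the least codimension of its irreducible components; for the empty set it is $\infty$. A {\em cone} is a nonempty closed subvariety of a vector space that is stable under dilations. Every irreducible component of a cone contains the origin. Hence, for a cone $Z\subset W$ and a linear subspace $L\subset W$, the theorem on the dimension of an intersection gives
\begin{equation}\label{slice}
\codim_W Z\ \ge\ \codim_L(Z\cap L).
\end{equation}

We write $\n_j\subset\Mat_j$ for the space of strictly upper triangular matrices, and put $y_+:=\max(y,0)$. A {\em linear form} is a nonzero homogeneous element of $F$ of degree $1$. The highest degree homogeneous component of $f\in F$ is denoted by $\ftop$.

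For $f\in F$, $B\in\Mat_n$ and $1\le\kappa\le n$, we consider the {\em rank locus}
\[
Z_\kappa(f,B):=\{X\in\Mat_n^m\mid \rk\,(f(X)-B)\le n-\kappa\}.
\]
Thus $Z_n(f,B)$ is the fiber of $f$ over $B$. We abbreviate $Z_\kappa(f):=Z_\kappa(f,0)$. For homogeneous $f$ of positive degree, this is a cone stable under simultaneous conjugation.

\subsection{Main result}
Along with the function \eqref{tau} we use, for $d\ge2$, the function
\[
\sigma_d(\kappa):=2\sum_{a\ge1}\big(\kappa-(d-1)a-\lceil a/2\rceil\big)_+ .
\]

\begin{theorem}\label{main}
Let $f\in F$ have degree $d\ge1$, and let $c$ be the codimension of $Z_\kappa(f,B)$ in $\Mat_n^m$.
\begin{enumerate}
\item[(i)] If $\ftop$ is a product of linear forms, then $c\ge\tau_d(\kappa)$. Equality holds for $f=x_1^d$ and $B=0$.
\item[(ii)] If $\ftop$ is not a product of linear forms, then $c\ge\sigma_d(\kappa)$.
\item[(iii)] In all cases, $c\ge\tau_d(\kappa)-\kappa$. If $\kappa\ge2d^2+d$, then $c\ge\tau_d(\kappa)$, and equality is possible only if $\ftop$ is a product of linear forms.
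\end{enumerate}
\end{theorem}

Theorem \ref{intro} is the case $\kappa=n$. Part (i) is proved in \S\ref{products} and part (ii) in \S\ref{end}. Part (iii) follows from these and from the next lemma.

\begin{lemma}\label{num}
Let $d\ge2$. One has $\sigma_d(\kappa)\ge\tau_d(\kappa)-\kappa$ for all $\kappa$, and $\sigma_d(\kappa)>\tau_d(\kappa)$ for $\kappa\ge 2d^2+d$.
\end{lemma}

\begin{proof}
We have $\tau_d(j+1)-\tau_d(j)=2\lfloor j/d\rfloor+1$. Summing over $0\le j<\kappa$ and putting $A:=\lfloor\kappa/d\rfloor$, we get
\[
\tau_d(\kappa)=\kappa+2\sum_{a=1}^{A}(\kappa-da).
\]
For $a\le A$, the $a$-th summand in the definition of $\sigma_d(\kappa)$ equals $\kappa-da+\lfloor a/2\rfloor$. Since $\sum_{a\le A}\lfloor a/2\rfloor=\lfloor A^2/4\rfloor$, it follows that
\[
\sigma_d(\kappa)\ \ge\ \tau_d(\kappa)-\kappa+2\lfloor A^2/4\rfloor .
\]
If $\kappa\ge2d^2+d$, then $A\ge2d+1$, so
$2\lfloor A^2/4\rfloor\ge (A+1)(A-1)/2\ge(A+1)d>\kappa$.
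\end{proof}

\subsection{Passage to the leading form}
For the application in \S\ref{lie}, we allow the matrices to range over a subspace $\g\subset\Mat_n$, which is either $\Mat_n$ itself or the space $\fsl_n$ of traceless matrices.

\begin{lemma}\label{lead}
One has $\dim\big(Z_\kappa(f,B)\cap\g^m\big)\le\dim\big(Z_\kappa(\ftop)\cap\g^m\big)$.
\end{lemma}

\begin{proof}
Let $Z$ be the variety on the left. The variety on the right contains $0$, so we may assume $\dim Z>0$. Put $s=n-\kappa+1$. The $s\times s$ minors of $f(X)-B$ have degree at most $ds$, and their components of degree $ds$ are the corresponding minors of $\ftop(X)$. The latter therefore vanish on the intersection of the projective closure of $Z$ with the hyperplane at infinity. The affine cone over that intersection has dimension $\dim Z$.
\end{proof}

\subsection{Products of linear forms}\label{products}
We prove Theorem \ref{main}(i). Consider first a single matrix. Let $\lambda$ be a partition of $\nu\le n$, with column lengths $\lambda'_1\ge\lambda'_2\ge\cdots$. Let $O_\lambda$ be the set of $Y\in\Mat_n$ whose restriction to the generalized kernel has Jordan type $\lambda$. Such a matrix is uniquely specified by two complementary subspaces of dimensions $\nu$ and $n-\nu$, a nilpotent operator of type $\lambda$ on the first, and an invertible operator on the second. Hence
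\[
\dim O_\lambda=2\nu(n-\nu)+\Big(\nu^2-\sum_i(\lambda_i')^2\Big)+(n-\nu)^2=n^2-\sum_i(\lambda'_i)^2 .
\]
On $O_\lambda$ one has $\dim\Ker Y^d=\lambda'_1+\cdots+\lambda'_d$. Minimizing $\sum(\lambda'_i)^2$ over the partitions for which this number is at least $\kappa$, we find
\begin{equation}\label{power}
\codim_{\Mat_n}\{Y\mid \rk Y^d\le n-\kappa\}=\tau_d(\kappa).
\end{equation}
This gives the equality in (i).

Now let $\ftop=\ell_1\cdots\ell_d$. Choose $p\in k^m$ at which none of the linear forms $\ell_i$ vanishes. On the subspace $L=\{(p_1Y,\ldots,p_mY)\mid Y\in\Mat_n\}$, the polynomial $\ftop$ is a nonzero multiple of $Y^d$. The inequality in (i) follows from Lemma \ref{lead}, \eqref{slice} and \eqref{power}.\qed

\subsection{Separating the two triangles}
Write a tuple $X\in\g^m$ as $X^-+X^0+X^+$, the sum of its strictly lower triangular, diagonal, and strictly upper triangular parts.

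\begin{proposition}\label{split}
Let $Z\subset\g^m$ be a cone stable under simultaneous conjugation by $GL_n$. Then
\[
\codim_{\g^m}Z\ \ge\ 2\codim_{\n_n^m}\big(Z\cap\n_n^m\big).
\]
\end{proposition}

\begin{proof}
Consider the cone
\[
\widetilde Z:=\{X\in\g^m\mid X^0+X^+\in Z\ \text{ and }\ X^0+X^-\in Z\}.
\]
We claim that $\dim Z\le\dim\widetilde Z$.

For $z\in k^\times$, let $s_z$ be the automorphism of $\g^m$ that multiplies the $(i,j)$ entry of each matrix by $z^{|i-j|}$. Let $Z_1$ be a component of $Z$ of maximal dimension. Let $\mathcal Z\subset\g^m\times\mathbb A^1$ be the closure of the set $\{(X,z)\mid z\ne0,\ s_z(X)\in Z_1\}$. The variety $\mathcal Z$ is irreducible of dimension $\dim Z+1$. It contains $(0,0)$, because $0\in Z_1$. Therefore its fiber over $z=0$ is nonempty and has dimension $\dim Z$.

Conjugating $s_z(X)$ by $\mathrm{diag}(z,z^2,\ldots,z^n)$, we obtain the tuple with entries $z^{|i-j|+i-j}X_{ij}$. These entries are polynomial in $(X,z)$. The tuple lies in $Z$ for all $(X,z)$ in a dense subset of $\mathcal Z$, hence for all $(X,z)\in\mathcal Z$. At $z=0$ it equals $X^0+X^+$. Conjugation by the inverse diagonal matrix shows in the same way that $X^0+X^-\in Z$ whenever $(X,0)\in\mathcal Z$. So the fiber of $\mathcal Z$ over $0$ lies in $\widetilde Z$, and the claim follows.

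Apply \eqref{slice} to $\widetilde Z$ and the subspace $L=\{X^0=0\}$. The intersection $\widetilde Z\cap L$ is the product of the set of strictly upper triangular tuples in $Z$ and the set of strictly lower triangular tuples in $Z$. Conjugation by the order reversing permutation matrix identifies the two factors. The proposition follows.
\end{proof}

\section{Triangular matrices}

\subsection{}
Throughout this section, $f$ is homogeneous of degree $d$ and is not a product of linear forms. In particular, $d\ge2$. Our goal is the following estimate.

\begin{proposition}\label{tri}
The variety $Z_\kappa(f)\cap\n_n^m$ has codimension at least $\frac12\sigma_d(\kappa)$ in $\n_n^m$.
\end{proposition}

We fix an irreducible component $U$ of $Z_\kappa(f)\cap\n_n^m$ and bound its codimension.

\subsection{Derivatives}
A homogeneous element $g\in F$ of positive degree has a unique expression $g=\sum_b(\pa_bg)\,x_b$. For $\xi\in k^m$, put $\pa_\xi:=\sum_b\xi^{(b)}\pa_b$, where the $\xi^{(b)}$ are the coordinates of $\xi$. Let $H:=(k^m)^d$. To $\eta=(\xi_1,\ldots,\xi_d)\in H$ we attach the polynomials
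\[
g_d^\eta:=f,\qquad g^\eta_{r-1}:=\pa_{\xi_r}\,g_r^\eta\quad(1\le r\le d).
\]
Thus $g_r^\eta$ is homogeneous of degree $r$, or zero. The constant $g_0^\eta$ is a multilinear function of $\xi_1,\ldots,\xi_d$ with the same coefficients as $f$, so it does not vanish identically.

For a tuple $Y$ of matrices, let $Y_{[j]}$ denote the tuple of their upper left $j\times j$ corners. An element $Y\in\n_j^m$ is the same thing as a pair $(Y',v)$, where $Y'=Y_{[j-1]}\in\n_{j-1}^m$ and $v=(v_1,\ldots,v_m)\in(k^{j-1})^m$ is formed by the last columns. For homogeneous $g$ of positive degree, block multiplication gives
\begin{equation}\label{block}
g(Y)=\begin{pmatrix}g(Y')&\sum_b(\pa_bg)(Y')\,v_b\\[2pt]0&0\end{pmatrix}.
\end{equation}
Hence $\rk g(Y)-\rk g(Y')$ is $0$ or $1$, and it is $0$ if and only if
\begin{equation}\label{cond}
\sum\nolimits_b(\pa_bg)(Y')\,v_b\ \in\ \im g(Y').
\end{equation}
For fixed $Y'$, this is a linear condition on $v$.

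Write $f=u\,h$, where $u$ is a product of as many linear forms as possible, with $u=1$ allowed. Put $t:=\deg u+1$. By assumption, $\deg h\ge2$ and $h$ has no linear left factor. In particular, $1\le t\le d-1$. We have
\begin{equation}\label{gt}
g_t^\eta=u\,\ell_\eta,\qquad g_{t-1}^\eta=\ell_\eta(\xi_t)\cdot u,\qquad\text{where}\quad \ell_\eta:=\pa_{\xi_{t+1}}\cdots\pa_{\xi_d}\,h .
\end{equation}
Here $\ell_\eta$ is a linear form or zero. One can write $h=\sum_w\ell_w\,w$, a sum over the words $w$ of length $d-t$. Each coefficient $\ell_w$ is of the form $\ell_\eta$, with the $\xi_i$ taken to be coordinate vectors. Since $h$ has no linear left factor, we conclude:
\begin{equation}\label{two}
\text{the elements $\ell_\eta$, $\eta\in H$, span a space of dimension at least $2$.}
\end{equation}

\subsection{Generic ranks}
For $0\le r\le d$ and $0\le j\le n$, put
\[
\rho_r(j):=\max\big\{\rk g_r^\eta(Y_{[j]})\ \big|\ (Y,\eta)\in U\times H\big\}.
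\]
The variety $U\times H$ is irreducible, so all these maxima are attained simultaneously on a dense open subset $\Omega$. By \eqref{block} and the definition of $U$, we have
\begin{equation}\label{array}
\rho_r(0)=0,\qquad \rho_0(j)=j,\qquad \rho_r(j)-\rho_r(j-1)\in\{0,1\},\qquad\rho_d(n)\le n-\kappa .
\end{equation}

The projection of $\Omega$ to $H$ is dense. The elements $\ell_\eta$, for $\eta$ in this projection, therefore span the space in \eqref{two}. We fix $\eta,\eta'$ in the projection such that $\ell_\eta$ and $\ell_{\eta'}$ are linearly independent. Note that $g_0^\eta$ and $g_0^{\eta'}$ are nonzero. By \eqref{gt}, both $g_{t-1}^\eta$ and $g_{t-1}^{\eta'}$ are then nonzero multiples of $u$.

For $0\le j\le n$, define a locally closed set
\[
\Sigma_j:=\big\{Y\in\n_j^m\ \big|\ \rk g_r^{\eta}(Y_{[i]})=\rk g_r^{\eta'}(Y_{[i]})=\rho_r(i)\ \text{ for all $0\le r\le d$, $0\le i\le j$}\big\}.
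\]
The fibers of $\Omega$ over $\eta$ and over $\eta'$ are nonempty open subsets of $U$, and their intersection lies in $\Sigma_n$. Thus
\begin{equation}\label{US}
\dim U\le\dim\Sigma_n .
\end{equation}

We say that an index $r\in\{1,\ldots,d\}$ {\em stalls at} $j$ if $\rho_r(j)=\rho_r(j-1)$. Put $e_t:=2$, and $e_r:=1$ for $r\ne t$. For $1\le j\le n$, define
\begin{equation}\label{cj}
c_j:=\max\Big(\{0\}\cup\big\{e_r\cdot\big(\rho_{r-1}(j-1)-\rho_r(j-1)\big)\ \big|\ r\text{ stalls at }j\big\}\Big).
\end{equation}

\begin{lemma}\label{cost}
The codimension of $\Sigma_n$ in $\n_n^m$ is at least $c_1+\cdots+c_n$.
\end{lemma}

\begin{proof}
It suffices to show that each fiber of the map $\Sigma_j\to\Sigma_{j-1}$, $(Y',v)\mapsto Y'$, lies in a linear subspace of $(k^{j-1})^m$ of codimension at least $c_j$. Fix $Y'\in\Sigma_{j-1}$ and an index $r$ that stalls at $j$. Put $\delta:=\rho_{r-1}(j-1)-\rho_r(j-1)$. Every $v$ in the fiber satisfies \eqref{cond} for $g=g_r^\eta$ and for $g=g_r^{\eta'}$.

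Take $g=g^\eta_r$. Substituting $v_b=\xi_r^{(b)}y$, with $y\in k^{j-1}$, turns the left side of \eqref{cond} into $g^\eta_{r-1}(Y')\,y$. So, as $v$ varies, the left side runs through a space of dimension at least $\rho_{r-1}(j-1)$. The space on the right has dimension $\rho_r(j-1)$. Hence \eqref{cond} defines a subspace of codimension at least $\delta$. This settles the case $r\ne t$.

Let $r=t$. For a linear form $\ell=\sum_b\alpha_bx_b$, write $\ell(v):=\sum_b\alpha_bv_b\in k^{j-1}$. By \eqref{gt}, the two conditions read
\[
u(Y')\,\ell_\eta(v)\in\im g_t^\eta(Y'),\qquad u(Y')\,\ell_{\eta'}(v)\in\im g_t^{\eta'}(Y').
\]
The matrix $u(Y')$ has rank $\rho_{t-1}(j-1)$, and both images have dimension $\rho_t(j-1)$. So each of the vectors $\ell_\eta(v)$ and $\ell_{\eta'}(v)$ is confined to a subspace of $k^{j-1}$ of codimension at least $\delta$. Since $\ell_\eta$ and $\ell_{\eta'}$ are linearly independent, the map $v\mapsto(\ell_\eta(v),\ell_{\eta'}(v))$ is onto $k^{j-1}\oplus k^{j-1}$. Together, the two conditions therefore have codimension at least $2\delta$.
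\end{proof}

\subsection{A minimum principle}
The next lemma uses nothing about the numbers $\rho_r(j)$ except \eqref{array}.

\begin{lemma}\label{min}
For each integer $a\ge1$, the number of $j\in\{1,\ldots,n\}$ with $c_j\ge a$ is at least
$\kappa-(d-1)a-\lceil a/2\rceil$.
\end{lemma}

\begin{proof}
Put $A_r:=\sum_{i=1}^r\lceil a/e_i\rceil$. Thus $A_0=0$ and $A_d=(d-1)a+\lceil a/2\rceil$. Consider the integers
\[
\mu(j):=\min_{0\le r\le d}\big(\rho_r(j)+A_r\big).
\]
By \eqref{array}, the sequence $\mu(j)$ is nondecreasing, with $\mu(0)=0$ and $\mu(n)\le n-\kappa+A_d$. Hence there are at least $\kappa-A_d$ values of $j$ such that $\mu(j)=\mu(j-1)$. We show that $c_j\ge a$ for each of them.

Choose $r$ at which the minimum $\mu(j)$ is attained. Then
\[
\rho_r(j)+A_r=\mu(j-1)\le\rho_r(j-1)+A_r\le\rho_r(j)+A_r,
\]
so equality holds throughout. In particular $\rho_r(j)=\rho_r(j-1)$. This forces $r\ge1$, because $\rho_0(j)=j$. So $r$ stalls at $j$. Moreover,
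\[
\rho_{r-1}(j-1)+A_{r-1}\ \ge\ \mu(j-1)=\rho_r(j-1)+A_r .
\]
Thus $\rho_{r-1}(j-1)-\rho_r(j-1)\ge\lceil a/e_r\rceil$, and \eqref{cj} gives $c_j\ge a$.
\end{proof}

\subsection{Proof of Proposition \ref{tri} and of Theorem \ref{main}}\label{end}
By \eqref{US} and Lemmas \ref{cost} and \ref{min}, we have
\[
\codim_{\n_n^m}U\ \ge\ \sum_{j=1}^nc_j=\sum_{a\ge1}\#\{j\mid c_j\ge a\}\ \ge\ \sum_{a\ge1}\big(\kappa-(d-1)a-\lceil a/2\rceil\big)_+=\tfrac12\,\sigma_d(\kappa).
\]
The component $U$ was arbitrary, so Proposition \ref{tri} is proved.

Now let $f\in F$ be any polynomial of degree $d$ such that $\ftop$ is not a product of linear forms. Apply Lemma \ref{lead}, then Proposition \ref{split} to the cone $Z_\kappa(\ftop)\cap\g^m$, and then Proposition \ref{tri} to $\ftop$. For $\g=\Mat_n$, as well as for $\g=\fsl_n$, this gives
\begin{equation}\label{final}
\codim_{\g^m}\big(Z_\kappa(f,B)\cap\g^m\big)\ \ge\ 2\codim_{\n_n^m}\big(Z_\kappa(\ftop)\cap\n_n^m\big)\ \ge\ \sigma_d(\kappa).
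\end{equation}
This proves part (ii) and completes the proof of Theorem \ref{main}.\qed

\section{Additional results and examples}

\subsection{Counting points}\label{points}
The passage from dimension to probability is standard, and we include it for completeness. We use the B\'ezout inequality \cite{He}: if $W$ is an irreducible affine variety and $P$ is a polynomial of degree at most $e$, where $e\ge 1$, then the degrees of the irreducible components of $W\cap\{P=0\}$ add up to at most $e\cdot\deg W$.

\begin{proof}[Proof of Corollary \ref{SZ}]
Let $k$ be an algebraic closure of $K$, and put $N=mn^2$. Let $c$ be the exponent in the statement. By Theorem \ref{intro}, the fiber $Z=\{f(X)=B\}\subset\mathbb A^N$ has codimension at least $c$.

We choose inductively $k$-linear combinations $P_1,\ldots,P_c$ of the entries of $f(X)-B$ such that all components of $\{P_1=\cdots=P_i=0\}$ have codimension $i$. This is possible: for $i<c$, no such component lies in $Z$, so a generic combination vanishes identically on none of them. Thus $Z$ is contained in a union of irreducible varieties of dimension $N-c$, whose degrees add up to at most $d^c$.

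It remains to check that an irreducible variety $W\subset\mathbb A^N$ has at most $\deg W\cdot|S|^{\dim W}$ points in $S^N$. This is clear if $W$ is a point. Otherwise some coordinate is nonconstant on $W$. Cut $W$ by the $|S|$ hyperplanes on which that coordinate takes a value in $S$, and use the B\'ezout inequality and induction on the dimension. We obtain $|Z\cap S^N|\le d^c|S|^{N-c}$, as required.
\end{proof}

To see that the exponent is optimal, let $n_1\ge\cdots\ge n_d$ attain the minimum in \eqref{tau}. Take a nilpotent matrix over $\mathbb F_q$ whose Jordan type has column lengths $n_1,\ldots,n_d$. Its $d$-th power is zero, and its centralizer in $\Mat_n(\mathbb F_q)$ has dimension $\tau_d(n)$. Since $|GL_n(\mathbb F_q)|\ge\frac14q^{n^2}$, its conjugacy class has at least $\frac14q^{n^2-\tau_d(n)}$ elements.

\subsection{Representation schemes}
For a finitely generated algebra $A$, let $\Rep_nA$ be the scheme of algebra homomorphisms $A\to\Mat_n$. If $A$ is a quotient of $F/(f)$, then $\Rep_nA$ is contained in the zero fiber of $f$. Hence Theorem \ref{main} gives the following result.

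\begin{corollary}
Let $A$ be generated by $m$ elements that satisfy a relation $f=0$ of degree $d\ge1$. Then, for all $n\ge2d^2+d$,
\[
\dim\Rep_nA\ \le\ mn^2-\tau_d(n)\ \le\ (m-1/d)\,n^2 .
\]
The first inequality is an equality for $A=F/(x_1^d)$. It is strict unless $\ftop$ is a product of linear forms.\qed
\end{corollary}

\subsection{Lie polynomials}\label{lie}
For $y\ge0$ and $\beta>0$, convexity gives $\sum_{a\ge1}(y-\beta a)_+\ge y^2/(2\beta)-y/2$. Taking $y=\kappa-\frac12$ and $\beta=d-\frac12$, we obtain
\begin{equation}\label{asym}
\sigma_d(\kappa)\ \ge\ \frac{(2\kappa-1)^2}{4d-2}-\kappa .
\end{equation}

Let $f\in F$ be a Lie polynomial of degree $d\ge2$. Then $\ftop$ vanishes on commuting variables, so it is not a product of linear forms. From \eqref{final}, with $\g=\fsl_n$ and $\kappa=n$, we deduce

\begin{corollary}
For a Lie polynomial $f$ of degree $d\ge2$, every fiber of the map $f:\fsl_n^m\to\fsl_n$ has codimension at least $(2n-1)^2/(4d-2)-n$.\qed
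\end{corollary}

The corresponding bound in \cite[Theorem D]{GH}, which applies to all simple Lie algebras in characteristic zero, is $(n^2-1)/(2\cdot10^5d^3)$. For large $n$ and $d$, our bound is within a factor of about $2$ of the truth. Indeed, $(\ad x_1)^{d-1}x_2$ vanishes whenever $X_1^{\lfloor d/2\rfloor}=0$, so its zero fiber has codimension at most $\tau_{\lfloor d/2\rfloor}(n)$.

\subsection{Examples}
We end with two examples that show the limits of Theorem \ref{main}.

\begin{example}
The standard polynomial of degree $d=2n$ vanishes identically on $\Mat_n$, by \cite{AL}. Here $\tau_d(n)=n$, so the bound $\tau_d(n)-n$ is attained. We do not know the least value of $n$ from which the bound $\tau_d(n)$ holds for all polynomials of degree $d$. For even $d$, it is greater than $d/2$ and at most $2d^2+d$.
\end{example}

\begin{example}
Let $d\ge2$ and $f=x_1^{d-1}x_2-x_2x_1^{d-1}$. This is not a product of linear forms, and its zero fiber contains all tuples with $X_1^{d-1}=0$. So that fiber has codimension at most $\tau_{d-1}(n)$. By \eqref{asym}, Theorem \ref{main}(ii) gives the lower bound $n^2/(d-\frac12)-O(n)$ for every polynomial of degree $d$ whose leading form is not a product of linear forms. The example shows that $d-\frac12$ cannot be replaced by a number smaller than $d-1$.
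\end{example}

\begin{thebibliography}{LS2}

\bibitem[AL]{AL} S. A. Amitsur, J. Levitzki, {\em Minimal identities for algebras.} Proc. Amer. Math. Soc. {\bf 1} (1950), 449--463.

\bibitem[BW]{BW} A. Bogdanov, H. Wee, {\em More on noncommutative polynomial identity testing.} Proc. 20th IEEE Conference on Computational Complexity (2005), 92--99.

\bibitem[DG]{DG} V. Drinfeld, D. Gaitsgory, {\em On a theorem of Braden.} Transform. Groups {\bf 19} (2014), 313--358.

\bibitem[GH]{GH} I. Glazer, Y. I. Hendel, {\em On singularity properties of word maps and applications to probabilistic Waring type problems.} arXiv:1912.12556.

\bibitem[He]{He} J. Heintz, {\em Definability and fast quantifier elimination in algebraically closed fields.} Theoret. Comput. Sci. {\bf 24} (1983), 239--277.

\bibitem[LS1]{LS1} M. Larsen, A. Shalev, {\em Fibers of word maps and some applications.} J. Algebra {\bf 354} (2012), 36--48.

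\bibitem[LS2]{LS2} M. Larsen, A. Shalev, {\em Almost PI algebras are PI.} arXiv:1910.05764.

\bibitem[Sc]{Sc} J. T. Schwartz, {\em Fast probabilistic algorithms for verification of polynomial identities.} J. ACM {\bf 27} (1980), 701--717.

\bibitem[Sp]{Sp} N. Spaltenstein, {\em The fixed point set of a unipotent transformation on the flag manifold.} Indag. Math. {\bf 38} (1976), 452--456.

\bibitem[Zi]{Zi} R. Zippel, {\em Probabilistic algorithms for sparse polynomials.} EUROSAM '79, Lecture Notes in Comput. Sci. {\bf 72}, Springer, 1979, 216--226.

\end{thebibliography}

\end{document}
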